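\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype,booktabs,xcolor}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black,urlcolor=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{\lvert #1\rangle}
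\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\CLD}{C_{\rm LD}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\poly}{poly}

\title{The List-Decoding Capacity of Qubit Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random stabilizer codes on qubits are list decodable from a $\rho$ fraction of errors at every rate below the hashing bound $1-H_2(\rho)-\rho\log_2 3$. The counting argument that proves optimality of random classical codes fails for degenerate quantum codes, and against stochastic noise degenerate codes do beat random ones.

We determine the list-decoding capacity of qubit codes at every radius outside an interval of length less than $0.0082$. For $\rho\le 0.1838$ it equals the hashing bound. For $\rho\ge(5-2\sqrt3)/8\approx0.192$ it is zero: every code that encodes $k$ qubits into $n$ needs lists of size $2^k/\poly(n)$. Both converses hold for all codes, including degenerate and non-additive ones. The depolarizing channel has positive quantum capacity at error rate $0.1948$, so the classical equality between list-decoding capacity and Shannon capacity fails for quantum codes.

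We also show that quantum LDPC codes on qubits come within $\eps$ of the hashing bound with list size $O(1/\eps)$. Hence they achieve list-decoding capacity at every rate above $0.0203$.
\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Introduction}\label{sec:intro}

For classical codes, list decoding has a complete capacity theorem. Random codes approach the Shannon capacity of the symmetric channel with constant list size, and a counting argument shows that nothing does better~\cite{ZP81,Eli91}. Random LDPC codes attain the same rate~\cite{MRRSW20}. This is the reason random codes serve as the benchmark for list decoding.

Quantum list decoding was introduced by Leung and Smith~\cite{LS08}. They proved that random stabilizer codes on qubits are list decodable from a $\rho$ fraction of errors at every rate below the \emph{hashing bound} $1-h(\rho)$, where
\[
   h(\rho)\defeq H_2(\rho)+\rho\log_2 3 .
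\]
Later work has concentrated on large alphabets, where the quantum Singleton bound supplies the converse~\cite{BGG24,BJMST24,GJS26,JM26}. In that regime Jeronimo, Ma and Shagrithaya~\cite{JMS26} extended the local-property framework of~\cite{LMS25} to CSS codes and gave explicit quantum LDPC (qLDPC) codes that match random ones.

On qubits, it has not been known whether the benchmark is the right one. The classical converse divides the number of errors by the number of syndromes. In a degenerate code many errors act identically and occupy a single place on the list, so this count proves nothing. The effect is real: on the depolarizing channel, degenerate codes achieve rates above the hashing bound~\cite{DSS98}. Moreover, every qLDPC code of large distance is degenerate. We therefore ask:
\begin{center}
\emph{Are random stabilizer codes optimal for list decoding on qubits,\\ and can qLDPC codes match them?}
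\end{center}

\paragraph{List decoding of stabilizer codes.}
Following~\cite{BGG24}, a stabilizer code on $n$ qubits is \emph{$(\rho,L)$-quantum list decodable} (QLD) if, for each syndrome, the Pauli errors of weight at most $\rho n$ with that syndrome fall into at most $L$ cosets of the stabilizer group.

\paragraph{List decoding of general codes.}
Our converses do not need a stabilizer group. An \emph{$((n,K))$ code} is an isometry $V:\C^K\to(\C^2)^{\otimes n}$, and its rate is $(\log_2K)/n$. A list decoder is a measurement whose outcome confines the remaining logical error to the span of a short list.

\begin{definition}[List-decodable code]\label{def:ld}
An $((n,K))$ code $V$ is \emph{$(\rho,L)$-list decodable} if there are finitely many operators $D_\sigma:(\C^2)^{\otimes n}\to\C^K$ with $\sum_\sigma D_\sigma^\dagger D_\sigma=I$ and the following property. For each $\sigma$ there are at most $L$ unitaries $U_{\sigma,1},U_{\sigma,2},\ldots$ on $\C^K$, pairwise orthogonal in the trace inner product, whose span contains $D_\sigma EV$ for every Pauli operator $E$ of weight at most $\rho n$.
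\end{definition}

For $L=1$ this is exact error correction. Every $(\rho,L)$-QLD stabilizer code satisfies the definition (Lemma~\ref{lem:stab}). The \emph{list-decoding capacity} $\CLD(\rho)$ is the supremum of the asymptotic rates of families of $(\rho,2^{o(n)})$-list-decodable codes.

\subsection*{Converse theorems}

Two radii appear in the results. Let $u_0=0.27401\ldots$ be the real root of $5u^3+u^2+3u-1$, and put
\begin{equation}\label{eq:radii}
   \rho_0\defeq\frac{3u_0^2}{1+3u_0^2}=0.18384\ldots,
   \qquad
   \rho_*\defeq\frac{5-2\sqrt3}{8}=0.19198\ldots .
\end{equation}
The hashing bound equals $0.0202\ldots$ at $\rho_0$ and vanishes at $0.1892\ldots$.

\begin{theorem}[Informal capacity theorem]\label{thm:inf-capacity}
For $\rho\le\rho_0$, a code whose rate exceeds the hashing bound by $\eps$ needs lists of size $2^{\eps n}/\poly(n)$. Consequently $\CLD(\rho)=1-h(\rho)$.
\end{theorem}

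\begin{theorem}[Informal threshold theorem]\label{thm:inf-threshold}
For $\rho\ge\rho_*$, every $((n,K))$ code needs lists of size $K/\poly(n)$. Consequently $\CLD(\rho)=0$.
\end{theorem}

To our knowledge, the capacity had not been determined at any radius in $(0,1/4)$. For stabilizer codes, upper bounds on the capacity of the depolarizing channel carry over to list decoding through~\cite{LS08}, but the best published ones vanish only at the no-cloning point $\rho=1/4$.

In the other direction, the depolarizing channel is now known to have positive capacity at error rates above $\rho_*$~\cite{AKL+26,KG26,ABL+26}. Theorem~\ref{thm:inf-threshold} therefore separates two quantities that coincide classically.

\begin{corollary}[Informal separation]\label{cor:inf-sep}
For $0.192\le\rho\le0.1948$, the depolarizing channel with error rate $\rho$ has positive quantum capacity, but no family of codes of positive rate is list decodable at radius $\rho$ with subexponential lists.
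\end{corollary}

The proofs compare two collision counts. Draw two errors of the same weight. In a list-decodable code, the chance that they share a syndrome is at most $L$ times the chance that they act identically. A low-weight stabilizer increases both chances, and the MacWilliams identity lets us compare the two increases one weight at a time. Below $\rho_0$, the first increase is always at least as large as the second. Above $\rho_0$ this fails. There we choose the weight of the errors according to the weight distribution of the code, using a reference function that is self-dual under the MacWilliams transform.

The squared Krawtchouk polynomial in this comparison is the one used by Ashikhmin and Litsyn~\cite{AL99} for their Hamming-type bound on exact codes. Zhang and Chen~\cite{ZC26} recently proved the quantum Hamming bound for all exact qubit codes. Both results concern $L=1$, and exact correction is impossible beyond radius $(3-\sqrt3)/8\approx0.158$ by a theorem of Rains~\cite{Rai03}. Sommers et al.~\cite{SJW+25} used MacWilliams duality to locate R\'enyi-2 thresholds under independent noise. The new ingredients here are the inequality for lists, the comparison up to $\rho_0$, and the self-dual test on errors of bounded weight.

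\subsection*{qLDPC codes at capacity}

\begin{theorem}[Informal qLDPC theorem]\label{thm:inf-ldpc}
Whenever $0<\eps<1-h(\rho)$, there are qLDPC codes on qubits of rate at least $1-h(\rho)-\eps$ that are $(\rho,O_\rho(1/\eps))$-QLD.
\end{theorem}

We use the construction of Mittal, Srivastava, Tulsiani and Wootters~\cite{MSTW26}, which applies the Alon--Edmonds--Luby (AEL) transform~\cite{AEL95,BGG24} and then independent random maps in the manner of Thommesen~\cite{Tho83}. They obtain the Gilbert--Varshamov bound and the hashing bound for stochastic noise from an estimate for a single error. Lists require an estimate for tuples of errors, some combinations of which may be stabilizers. We prove one, using an inner code modeled on the robust gadgets of~\cite{JMS26}. The list size then follows from the increasing-chain argument of Guruswami, H{\aa}stad and Kopparty~\cite{GHK11}.

\subsection*{Main-result map}

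\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Informal statement & Formal result & Content\\
\midrule
Theorem~\ref{thm:inf-capacity} & Theorem~\ref{thm:capacity}, Corollary~\ref{cor:capacity} & The hashing bound is optimal up to $\rho_0$\\
Theorem~\ref{thm:inf-threshold} & Theorem~\ref{thm:threshold} & Zero capacity from $\rho_*$ on\\
Corollary~\ref{cor:inf-sep} & Corollary~\ref{cor:sep} & Separation from stochastic noise\\
Theorem~\ref{thm:inf-ldpc} & Theorem~\ref{thm:ldpc} & qLDPC codes with lists of size $O(1/\eps)$\\
\bottomrule
\end{tabular}
\end{center}

\subsection*{Contributions and organization}

\begin{enumerate}[leftmargin=2em,label=\textup{(\arabic*)}]
\item Section~\ref{sec:moment} derives linear inequalities on the weight enumerator of any list-decodable code.
\item Section~\ref{sec:exponents} estimates both sides of these inequalities and proves a duality between them.
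\item Section~\ref{sec:converse} proves the two converse theorems.
\item Section~\ref{sec:ldpc} constructs the qLDPC codes, and Section~\ref{sec:consequences} collects the consequences.
\end{enumerate}
We do not determine the capacity for $\rho_0<\rho<\rho_*$, where it is less than $0.0203$. The codes of Theorem~\ref{thm:inf-ldpc} are random, and we do not give an efficient decoder for them.

\section{Preliminaries}\label{sec:prelims}

Logarithms are binary, except for $\ln$. We label the Hermitian Pauli operators on $n$ qubits by $\cE_n\defeq(\F_2^2)^n$ and use the same letter for an operator and its label. Multiplication corresponds to addition of labels, up to phase. Two operators commute exactly when the symplectic form $\ip EF$ vanishes. The weight $\wt(E)$ counts the nonzero coordinates. A stabilizer code is given by an isotropic subspace $S\le\cE_n$, and its normalizer is $N=S^\perp$. A family of stabilizer codes is \emph{qLDPC} if it has generators of bounded weight, with every qubit in a bounded number of them.

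\begin{lemma}[Stabilizer lists]\label{lem:stab}
A $(\rho,L)$-QLD stabilizer code is $(\rho,L)$-list decodable.
\end{lemma}

\begin{proof}
For each syndrome $\sigma$ fix a Pauli operator $T_\sigma$ with that syndrome, and put $D_\sigma=V^\dagger T_\sigma^\dagger$. The syndrome spaces decompose $(\C^2)^{\otimes n}$, so $\sum_\sigma D_\sigma^\dagger D_\sigma=I$. If $E$ does not have syndrome $\sigma$, then $D_\sigma EV=0$. Otherwise $D_\sigma EV$ is, up to phase, the logical Pauli operator of the coset $T_\sigma+E+S$. At most $L$ cosets arise from errors of weight at most $\rho n$, and distinct logical Pauli operators are trace-orthogonal.
\end{proof}

\subsection{Weight enumerators}

For an $((n,K))$ code with projector $\Pi=VV^\dagger$, define
\[
   a(E)\defeq\frac{|\Tr\Pi E|^2}{K^2},\qquad
   b(E)\defeq\frac{\Tr(\Pi E\Pi E)}{K},\qquad
   A_j\defeq\sum_{\wt(E)=j}a(E).
\]
Thus $A_j\ge0$ and $A_0=1$. For a stabilizer code, $a$ and $b$ are the indicator functions of $S$ and $N$. Expanding $\Pi=2^{-n}\sum_F\Tr(\Pi F)F$ gives the quantum MacWilliams identity~\cite{SL97}:
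\begin{equation}\label{eq:macwilliams}
   b(E)=\frac K{2^n}\sum_F(-1)^{\ip EF}a(F).
\end{equation}

For any label $E$ of weight $j$, define the \emph{Krawtchouk value} and the \emph{overlap number}
\[
   \cK_r(j)\defeq\sum_{\wt(F)=r}(-1)^{\ip EF},
   \qquad
   P_r(j)\defeq\bigl|\{F:\wt(F)=\wt(F+E)=r\}\bigr| .
\]
Both depend on $E$ only through $j$.

\subsection{Three functions}

For $t\in[0,1]$ put
\[
   \alpha(t)\defeq\frac{3t}{1+3t},\qquad
   \iota(t)\defeq\frac{1-t}{1+3t},\qquad
   \beta(t)\defeq\frac{2t(1+t)}{1+3t^2}.
\]
The map $\iota$ is a decreasing involution of $[0,1]$. Direct substitution gives
\begin{equation}\label{eq:identities}
\begin{gathered}
   \alpha=\tfrac34(1-\iota),\qquad
   (1+3t)(1+3\iota(t))=4,\\
   \beta(t)=\iota(\iota(t)^2),\qquad
   (1+3t^2)(1+3\beta(t))=(1+3t)^2 .
\end{gathered}
\end{equation}
In particular, $\beta$ is an increasing bijection of $[0,1]$. We also use
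\begin{equation}\label{eq:gibbs}
   h(x)\le\log(1+3t)-x\log t\quad(t>0),\qquad\text{with equality if }x=\alpha(t).
\end{equation}
Finally, the rule
\[
   \gamma(\alpha(u^2))\defeq\alpha(\iota(u)^2)\qquad(0<u<1)
\]
defines a decreasing involution $\gamma$ of $(0,3/4)$.

\section{A second-moment inequality}\label{sec:moment}

The following proposition is the only place where the converses use Definition~\ref{def:ld}. For a stabilizer code, its left side counts the pairs of weight-$r$ errors with equal syndromes, and the sum on its right side counts the stabilizer-equivalent pairs.

\begin{proposition}[Collision inequality]\label{prop:moment}
If an $((n,K))$ code is $(\rho,L)$-list decodable, then for every integer $0\le r\le\rho n$,
\[
   \frac K{2^n}\sum_{j=0}^nA_j\,\cK_r(j)^2\le L\sum_{j=0}^nA_j\,P_r(j).
\]
\end{proposition}

\begin{proof}
Let $\ket F$ be orthonormal vectors indexed by the labels of weight $r$. Put
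\[
   W=\sum_{\wt(F)=r}FV\otimes\bra F,\qquad
   \Gamma=W^\dagger W,\qquad
   \Omega=\frac1K\Tr_{\C^K}\Gamma .
\]
The $(F,F')$ block of $\Gamma$ is $V^\dagger FF'V$. Hence
\begin{equation}\label{eq:traces}
   \Tr\Gamma^2=K\sum_{F,F'}b(F+F'),\qquad
   \Tr\Omega^2=\sum_{F,F'}a(F+F')=\sum_jA_jP_r(j).
\end{equation}

By Definition~\ref{def:ld}, $D_\sigma W=\sum_iU_{\sigma,i}\otimes\bra{c_{\sigma,i}}$ for some vectors $c_{\sigma,i}$, with at most $L$ terms. The operator Cauchy--Schwarz inequality gives
\[
   (D_\sigma W)^\dagger(D_\sigma W)\preceq L\sum_iI\otimes\ket{c_{\sigma,i}}\bra{c_{\sigma,i}} .
\]
Since the $U_{\sigma,i}$ are trace-orthogonal unitaries, the partial trace of the left side over $\C^K$ equals $K\sum_i\ket{c_{\sigma,i}}\bra{c_{\sigma,i}}$. Summing over $\sigma$ therefore yields $\Gamma\preceq L\,I\otimes\Omega$. As $\Gamma\succeq0$,
\[
   \Tr\Gamma^2\le L\Tr\bigl(\Gamma(I\otimes\Omega)\bigr)=LK\Tr\Omega^2 .
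\]
By~\eqref{eq:macwilliams}, $\sum_{F,F'}b(F+F')=2^{-n}K\sum_jA_j\cK_r(j)^2$. Substituting this and~\eqref{eq:traces} proves the claim.
\end{proof}

\section{Exponents and their duality}\label{sec:exponents}

We now bound $P_r$ from above and $\cK_r$ from below. Throughout this section $0<\rho\le1/4$ and $r=\lfloor\rho n\rfloor$.

\subsection{The overlap exponent}

For $0\le y\le2\rho$ define
\begin{equation}\label{eq:pi}
   \pi_\rho(y)\defeq\inf_{0<u\le1}\bigl[\log(1+3u^2)+y\log\beta(u)-2\rho\log u\bigr],
\end{equation}
and put
\[
   R(y,u)\defeq(1-y)\,\alpha(u^2)+y\,\frac{1+2u}{2+2u}.
\]
As $u$ runs over $[0,1]$, the function $R(y,u)$ increases strictly from $y/2$ to $3/4$.

\begin{lemma}[Overlap bound]\label{lem:overlap}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item $P_r(j)\le2^{n\pi_\rho(j/n)}$ for $j\le2\rho n$, and $P_r(j)=0$ for larger $j$.
\item $\pi_\rho$ is continuous and $\pi_\rho(0)=h(\rho)$. For $y<2\rho$, the infimum in~\eqref{eq:pi} is attained at the solution $u$ of $R(y,u)=\rho$, and $\pi_\rho'(y)=\log\beta(u)$.
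\item If $0<\rho'\le\rho$, then $\pi_{\rho'}-\pi_\rho$ is nonincreasing on $[0,2\rho']$.
\item $\pi_\rho(y)+h(y)\le2h(\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $P_r(j)$ is the coefficient of $u^rv^r$ in $(1+3uv)^{n-j}(u+v+2uv)^j$. It vanishes for $j>2r$. Setting $v=u\le1$ and using $r\le\rho n$ gives (a).

The bracket in~\eqref{eq:pi} equals $(1-y)\log(1+3u^2)+y\log(2u+2u^2)-2\rho\log u$, which is nonnegative. So $\pi_\rho$ is a finite infimum of affine functions on an interval, and is continuous. The derivative of the bracket with respect to $\log u$ is $2(R(y,u)-\rho)$. This identifies the minimizer, which depends smoothly on $y<2\rho$, and the formula for $\pi'_\rho$ follows. The value at $0$ is given by~\eqref{eq:gibbs}. This proves (b). The minimizer increases with $\rho$, which gives (c).

For (d), choose $u$ with $\alpha(u)=\rho$ in~\eqref{eq:pi}, and bound $h(y)$ by~\eqref{eq:gibbs} with $t=\beta(u)$. By~\eqref{eq:identities}, the sum is $2\log(1+3u)-2\rho\log u=2h(\rho)$.
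\end{proof}

\subsection{The Krawtchouk exponent}

For $\theta\in[0,1]$, let $u\in(0,1)$ be the unique solution of
\begin{equation}\label{eq:chart}
   \rho=\theta\,\alpha(u)+(1-\theta)\,\alpha(u^2).
\end{equation}
Since $\alpha(u)>\alpha(u^2)$, it is a smooth and strictly decreasing function of $\theta$. Define
\begin{equation}\label{eq:kappa}
   s=\iota(u),\qquad x=(1-\theta)\,\alpha(s^2),\qquad
   \kappa_\rho(x)\defeq\log(1+3u)+x\log s-\rho\log u .
\end{equation}

\begin{lemma}[Krawtchouk bound]\label{lem:kraw}
The map $\theta\mapsto x$ is a decreasing bijection from $[0,1]$ onto $[0,\gamma(\rho)]$, so $\kappa_\rho$ is well defined there. It satisfies $\kappa_\rho(0)=h(\rho)$ and $\kappa_\rho'(x)=\log s$. For every integer $0\le j\le\gamma(\rho)n$,
\[
   \cK_r(j)\ge\frac{2^{n\kappa_\rho(j/n)}}{9(n+1)^2}.
\]
\end{lemma}

\begin{proof}
Put
\[
   \chi(x,s)\defeq(1-x)s+\frac{2x}3+\frac x{3s}=s+x\,\frac{(1-s)(1+3s)}{3s}.
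\]
Substituting $x=(1-\theta)\alpha(s^2)$ and using $\beta(s)=\iota(u^2)$, we get
\begin{equation}\label{eq:char}
   \chi(x,s)=\theta s+(1-\theta)\beta(s)=\theta\,\iota(u)+(1-\theta)\,\iota(u^2)=1-\tfrac43\rho .
\end{equation}
On this curve $\partial_x\chi>0$ and $\partial_s\chi=1-x/\alpha(s^2)=\theta$. So $x$ is strictly decreasing in $s$, while $s$ is strictly increasing in $\theta$. At $\theta=0$ we have $x=\gamma(\rho)$. At $\theta=1$ we have $x=0$, and $\kappa_\rho(0)=h(\rho)$ by~\eqref{eq:gibbs}.

With $x$ held fixed, the derivative of $\log(1+3u)+x\log\iota(u)-\rho\log u$ with respect to $\log u$ is $\frac34(1-\chi(x,\iota(u)))-\rho$. This vanishes by~\eqref{eq:char}. Hence $\kappa_\rho'(x)=\log s$.

Summing $(-1)^{\ip EF}$ over the $3n$ labels at distance one from $E$ multiplies it by $3n-4\wt(F)$. With $\xi=i/n$, this gives the recurrence
\[
   (1-\xi)\,\cK_r(i+1)+\frac{2\xi}3\,\cK_r(i)+\frac\xi3\,\cK_r(i-1)=\Bigl(1-\frac{4r}{3n}\Bigr)\cK_r(i).
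\]
Let $s_i$ be the value of $s$ at $x=i/n$. We claim that $\cK_r(i+1)\ge s_i\cK_r(i)>0$ for $0\le i\le\gamma(\rho)n$. For $i\ge1$, the induction hypothesis and $s_{i-1}\ge s_i$ give $\cK_r(i-1)\le\cK_r(i)/s_i$. For $i=0$ that term of the recurrence is absent. In both cases, by~\eqref{eq:char},
\[
   (1-\xi)\,\cK_r(i+1)\ge\Bigl(1-\frac{4\rho}3-\frac{2\xi}3-\frac\xi{3s_i}\Bigr)\cK_r(i)=(1-\xi)\,s_i\,\cK_r(i).
\]
This proves the claim. Since $s$ decreases with $x$,
\[
   \cK_r(j)\ge\cK_r(0)\prod_{i<j}s_i\ge\cK_r(0)\,2^{n(\kappa_\rho(j/n)-h(\rho))}.
\]
Finally, $\cK_r(0)=\binom nr3^r\ge2^{nh(r/n)}/(n+1)$. Concavity of $h$ and $h(0)=0$ give $h(\rho)-h(r/n)\le h(\rho-r/n)\le\frac1n\log(3en)$. Thus $\cK_r(0)\ge2^{nh(\rho)}/(9(n+1)^2)$.
\end{proof}

\subsection{Duality}

The same parameter $u$ describes one point of each exponent. The link is the identity
\begin{equation}\label{eq:R-chart}
   R\bigl(\theta\,\alpha(\beta(u)),\,u\bigr)=\theta\,\alpha(u)+(1-\theta)\,\alpha(u^2)
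   \qquad(0\le\theta\le1,\ 0<u<1).
\end{equation}
To verify it, note that
\[
   \alpha(\beta(u))=\frac{6u(1+u)}{(1+3u)^2},\qquad
   \frac{1+2u}{2+2u}-\alpha(u^2)=\frac{(1-u)(1+3u)}{2(1+u)(1+3u^2)},
\]
and that the product of these two quantities is
\begin{equation}\label{eq:Delta}
   \Delta(u)\defeq\alpha(u)-\alpha(u^2)=\frac{3u(1-u)}{(1+3u)(1+3u^2)} .
\end{equation}

\begin{lemma}[Dual points]\label{lem:dual}
Let $(\rho,\theta,u)$ satisfy~\eqref{eq:chart}, and put
\[
   t=\beta(u),\qquad t'=\iota(u)^2,\qquad y=\theta\,\alpha(t),\qquad x=(1-\theta)\,\alpha(t').
\]
Then $y<2\rho$, $x\le\gamma(\rho)$, and
\begin{equation}\label{eq:dual}
   2\kappa_\rho(x)-\pi_\rho(y)=\log(1+3t)+x\log t'-y\log t .
\end{equation}
In particular,
\begin{equation}\label{eq:edge}
   2\kappa_\rho(x)=2+h(\rho)-h(x)\qquad\text{at }x=\gamma(\rho).
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:R-chart}, $\rho=R(y,u)>y/2$, so $u$ is the minimizer in~\eqref{eq:pi}. Subtract~\eqref{eq:pi} from twice~\eqref{eq:kappa}. The terms $2\rho\log u$ cancel, and $(1+3u)^2/(1+3u^2)=1+3t$. This gives~\eqref{eq:dual}. For $\theta=0$ we have $y=0$ and $x=\alpha(t')=\gamma(\rho)$. Since $(1+3t)(1+3t')=4$, the right side of~\eqref{eq:dual} is then $2-h(x)$ by~\eqref{eq:gibbs}.
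\end{proof}

\subsection{Choosing the error weight}

Proposition~\ref{prop:moment} holds for every weight up to $\rho n$. The next lemma chooses the weight after seeing the code.

\begin{lemma}[Reference functions]\label{lem:reference}
Let $\Phi:[0,2\rho]\to\R$ be continuous and let $\Lambda\in\R$. Suppose that for every $x\in[0,2\rho]$ there is a radius $\rho'\in(0,\rho]$ with $x\le\gamma(\rho')$ and
\begin{equation}\label{eq:test}
   2\kappa_{\rho'}(x)-\Phi(x)\ \ge\ \Lambda+\max_{0\le y\le2\rho'}\bigl(\pi_{\rho'}(y)-\Phi(y)\bigr).
\end{equation}
Then every $(\rho,L)$-list-decodable $((n,K))$ code satisfies
\[
   L\ge\frac{K\,2^{(\Lambda-1)n}}{81(n+1)^5}.
\]
\end{lemma}

\begin{proof}
Let $M$ be the maximum of $A_j2^{n\Phi(j/n)}$ over the integers $0\le j\le2\rho n$, attained at $j_*$. Since $A_0=1$, we have $M>0$. Take the radius $\rho'$ supplied for $x=j_*/n$, and let $c$ be the maximum in~\eqref{eq:test}. Apply Proposition~\ref{prop:moment} with weight $\lfloor\rho'n\rfloor$.

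By Lemma~\ref{lem:overlap}(a), the right side is at most $L(n+1)M2^{cn}$. All terms on the left side are nonnegative. By Lemma~\ref{lem:kraw} and~\eqref{eq:test}, the term $j_*$ alone contributes at least $2^{-n}KM2^{(\Lambda+c)n}/(81(n+1)^4)$. Comparing the two bounds proves the claim.
\end{proof}

\section{Converse theorems}\label{sec:converse}

Both converses depend on comparing the slopes of $\pi$ and $2\kappa$. We first reduce this comparison to a function of one variable.

\subsection{The matching radius}

Fix $0<\rho\le1/4$. For $\theta\in[0,1]$ define $z,u\in(0,1)$ and $y(\theta),w(\theta)$ by
\begin{equation}\label{eq:matching}
\begin{aligned}
   \rho&=(1-\theta)\,\alpha(z)+\theta\,\alpha(z^2), &\qquad \beta(u)&=\iota(z)^2,\\
   y(\theta)&=\theta\,\alpha(\iota(z)^2), & w(\theta)&=\theta\,\alpha(u)+(1-\theta)\,\alpha(u^2).
\end{aligned}
\end{equation}
Apply Lemma~\ref{lem:kraw} with $1-\theta$ in place of $\theta$. It shows that $y(\theta)$ increases from $0$ to $\gamma(\rho)$, and that $2\kappa_\rho'(y(\theta))=\log\beta(u)$. By~\eqref{eq:R-chart}, $R(y(\theta),u)=w(\theta)$. So Lemma~\ref{lem:overlap}(b) gives, for every radius $\rho'\le1/4$ with $y(\theta)<2\rho'$,
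\begin{equation}\label{eq:sign}
   \operatorname{sign}\bigl(\pi'_{\rho'}(y(\theta))-2\kappa'_\rho(y(\theta))\bigr)=\operatorname{sign}\bigl(\rho'-w(\theta)\bigr).
\end{equation}
We call $w(\theta)$ the \emph{matching radius}.

Applying $\iota$ to the equation $\beta(u)=\iota(z)^2$ shows that it is equivalent to $\iota(u)^2=\beta(z)$. Thus $z\mapsto u$ is a decreasing involution of $(0,1)$. Its fixed point is
\[
   z_*\defeq\iota(1/\sqrt3)=0.1547\ldots,\qquad\text{where }\beta(z_*)=\iota(z_*)^2=\tfrac13 .
\]
The equation $\beta(u)=\iota(u^2)^2$ simplifies to $5u^3+u^2+3u-1=0$. Hence the involution exchanges $u_0^2$ and $u_0$. In these terms, the radii in~\eqref{eq:radii} are
\[
   \rho_0=\alpha(u_0^2),\qquad
   \rho_*=\tfrac12\bigl(\alpha(z_*)+\alpha(z_*^2)\bigr)=\tfrac38\bigl(2-\tfrac1{\sqrt3}-\beta(\tfrac1{\sqrt3})\bigr).
\]

\begin{lemma}[Shape of the matching radius]\label{lem:shape}
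\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\rho\le\rho_0$, then $w(\theta)\ge\rho$ for all $\theta\in[0,1]$.
\item If $\rho=\rho_*$, then $w$ is increasing on $[0,\frac12]$, with $w(\frac12)=\rho_*$ and $y(\frac12)=\frac14$.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $\theta$, decreasing $\rho$ decreases $z$, and so increases $u$ and $w(\theta)$. It therefore suffices to prove (a) for $\rho=\rho_0$. In that case $(z,u)=(u_0^2,u_0)$ at $\theta=0$ and $(z,u)=(u_0,u_0^2)$ at $\theta=1$, so
\begin{equation}\label{eq:ends}
   w(0)=w(1)=\rho_0 .
\end{equation}
In case (b) we have $z=u=z_*$ at $\theta=\frac12$, which gives the stated values. Also $z>u_0^2$ at $\theta=0$, because $\rho_*>\rho_0$. Since $z$ increases with $\theta$, on the range of $\theta$ under consideration in either case we have
\begin{equation}\label{eq:range}
   z,u\in[u_0^2,u_0]\subset[0.07,0.28],\qquad\min\{z,u\}\le z_*<0.16 .
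\end{equation}

\emph{The derivative of $w$.} The relation between $z$ and $u$ can be written $(1+3\iota(z)^2)(1+3\iota(u)^2)=4$. Moreover $1+3\iota(z)^2=4(1+3z^2)/(1+3z)^2$. Logarithmic differentiation gives
\[
   \Delta(z)\,d\ln z+\Delta(u)\,d\ln u=0,
\]
with $\Delta$ as in~\eqref{eq:Delta}. Define
\[
   M_1(z)\defeq\frac{z\,\alpha'(z)}{\Delta(z)^2}=\frac{(1+3z^2)^2}{3z(1-z)^2},\qquad
   M_0(z)\defeq\frac{2z^2\alpha'(z^2)}{\Delta(z)^2}=\frac2{3\,\iota(z)^2},
\]
and put $M=(1-\theta)M_1(z)+\theta M_0(z)$. Differentiating~\eqref{eq:matching} yields
\begin{equation}\label{eq:flow}
   \frac{d\ln z}{d\theta}=\frac1{\Delta(z)M},\qquad
   \frac{d\ln u}{d\theta}=-\frac1{\Delta(u)M},
\end{equation}
and then
\[
   w'(\theta)=\frac{\Delta(u)}M\bigl(M-\theta M_1(u)-(1-\theta)M_0(u)\bigr).
\]
Since $\iota(u)^2=\beta(z)$, we have $M_0(u)=(1+3z^2)/(3z(1+z))$. Therefore
\[
   M_1(z)-M_0(u)=\Theta(z)\defeq\frac{(1+3z^2)(3+2z+3z^2)}{3(1-z)^2(1+z)},
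\]
and symmetrically $M_1(u)-M_0(z)=\Theta(u)$. So for $0<\theta<1$, the derivative $w'(\theta)$ has the sign of
\[
   G(\theta)\defeq\ln\frac{(1-\theta)\,\Theta(z)}{\theta\,\Theta(u)} .
\]

\emph{The function $G$ is decreasing.} By~\eqref{eq:flow},
\[
   G'(\theta)=-\frac1{\theta(1-\theta)}+\frac{\zeta(z)+\zeta(u)}M,
\]
where
\[
   \zeta(z)\defeq\frac{z\,\Theta'(z)}{\Theta(z)\Delta(z)}
   =\Bigl(\frac{6z}{1+3z^2}+\frac{2+6z}{3+2z+3z^2}+\frac2{1-z}-\frac1{1+z}\Bigr)\frac{(1+3z)(1+3z^2)}{3(1-z)} .
\]
On $(0,\frac12)$, each of the four signed terms in the parenthesis is increasing, their sum is positive, and the last factor is positive and increasing. So~\eqref{eq:range} gives
\[
   \zeta(z)+\zeta(u)\le\zeta(0.16)+\zeta(0.28)<2.1+4.6=6.7 .
\]
On the other hand, Cauchy--Schwarz gives
\[
   \frac M{\theta(1-\theta)}=\frac{M_1(z)}\theta+\frac{M_0(z)}{1-\theta}\ge\Bigl(\sqrt{M_1(z)}+\sqrt{M_0(z)}\Bigr)^2 .
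\]
By the AM--GM inequality, $(3z)^{-1/2}+\sqrt6\,z\ge3(\sqrt6/12)^{1/3}>1.76$. Hence
\[
   \sqrt{M_1(z)}+\sqrt{M_0(z)}\ge\frac{(3z)^{-1/2}+\sqrt6\,z+\sqrt{2/3}}{1-z}>\frac{1.76+0.81}{0.93}>2.7 .
\]
Since $2.7^2>6.7$, we conclude that $G'<0$.

For (a), the derivative $w'$ can change sign only from positive to negative. So $w$ attains its minimum at an endpoint, and~\eqref{eq:ends} finishes the proof. For (b), $G(\frac12)=0$, so $G>0$ on $(0,\frac12)$.
\end{proof}

\subsection{The hashing bound is optimal}

\begin{theorem}[Strong converse at the hashing bound]\label{thm:capacity}
Let $0<\rho\le\rho_0$. Every $(\rho,L)$-list-decodable $((n,K))$ code satisfies
\[
   L\ge\frac{K\,2^{-(1-h(\rho))n}}{81(n+1)^5}.
\]
\end{theorem}

\begin{proof}
We verify the hypothesis of Lemma~\ref{lem:reference} with $\Phi=\pi_\rho$ and $\Lambda=h(\rho)$. Let $x\in[0,2\rho]$.

If $x\le\gamma(\rho)$, take $\rho'=\rho$, so that the maximum in~\eqref{eq:test} is zero. By~\eqref{eq:sign} and Lemma~\ref{lem:shape}(a), the function $2\kappa_\rho-\pi_\rho$ is nondecreasing on $[0,x]$. Its value at $0$ is $h(\rho)$, so~\eqref{eq:test} holds.

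If $x>\gamma(\rho)$, take $\rho'=\gamma(x)<\rho$. By Lemma~\ref{lem:overlap}(c), the maximum in~\eqref{eq:test} is attained at $0$ and equals $h(\rho')-h(\rho)$. By~\eqref{eq:edge} and Lemma~\ref{lem:overlap}(d),
\[
   2\kappa_{\rho'}(x)-\pi_\rho(x)=2+h(\rho')-h(x)-\pi_\rho(x)\ge2+h(\rho')-2h(\rho)\ge h(\rho'),
\]
where the last step uses $h(\rho)\le1$. This is~\eqref{eq:test}.
\end{proof}

\subsection{The zero-rate threshold}

At radius $\rho_*$, the graphs of $2\kappa_\rho-1$ and $\pi_\rho$ touch at $1/4$. We follow the first to the left of this point and the second to the right. Lemma~\ref{lem:dual} exchanges the two halves.

\begin{theorem}[Zero-rate threshold]\label{thm:threshold}
Let $\rho\ge\rho_*$. Every $(\rho,L)$-list-decodable $((n,K))$ code satisfies
\[
   L\ge\frac K{81(n+1)^5}.
\]
\end{theorem}

\begin{proof}
We may assume that $\rho=\rho_*$. Define
\[
   \Phi(y)\defeq
   \begin{cases}
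      2\kappa_\rho(y)-1, & 0\le y\le\frac14,\\
      \pi_\rho(y), & \frac14\le y\le2\rho .
   \end{cases}
\]
Lemma~\ref{lem:dual} with $\theta=\frac12$ and $u=z_*$ gives $2\kappa_\rho(\frac14)-\pi_\rho(\frac14)=1$. So $\Phi$ is well defined and continuous.

For $\theta\in[0,\frac12]$, Lemma~\ref{lem:shape}(b) gives $w(\theta)\le\rho$. We claim that
\begin{equation}\label{eq:tangent}
   \pi_{w(\theta)}-\Phi\ \text{ attains its maximum over }[0,2w(\theta)]\text{ at }y(\theta).
\end{equation}
Every point of $[0,\frac14]$ equals $y(\theta')$ for some $\theta'\in[0,\frac12]$. By~\eqref{eq:sign}, at such a point below $2w(\theta)$ the derivative of $\pi_{w(\theta)}-\Phi$ has the sign of $w(\theta)-w(\theta')$. By Lemma~\ref{lem:shape}(b), this is positive for $\theta'<\theta$ and negative for $\theta'>\theta$. To the right of $\frac14$, the function is nonincreasing by Lemma~\ref{lem:overlap}(c). This proves~\eqref{eq:tangent}.

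We now verify~\eqref{eq:test} with $\Lambda=1$. With $u$ as in~\eqref{eq:matching}, put $x(\theta)=(1-\theta)\alpha(\iota(u)^2)$. This function is continuous, with $x(\frac12)=\frac14$ and $x(0)=\gamma(w(0))$. Let $x\in[0,2\rho]$.

\emph{Case 1: $x\le\frac14$.} Take $\rho'=\rho=w(\frac12)$. By~\eqref{eq:tangent}, the maximum in~\eqref{eq:test} is zero. The left side equals $1$ by the definition of $\Phi$.

\emph{Case 2: $\frac14<x\le x(0)$.} Choose $\theta\in[0,\frac12]$ with $x=x(\theta)$, and take $\rho'=w(\theta)$. Write $y=y(\theta)$, $t=\beta(u)=\iota(z)^2$ and $t'=\iota(u)^2=\beta(z)$. Apply Lemma~\ref{lem:dual} to $(\rho',\theta,u)$ and to $(\rho,1-\theta,z)$. We get $x\le\gamma(\rho')$ and
\begin{align*}
   2\kappa_{\rho'}(x)-\pi_{\rho'}(y)&=\log(1+3t)+x\log t'-y\log t,\\
   2\kappa_\rho(y)-\pi_\rho(x)&=\log(1+3t')+y\log t-x\log t' .
\end{align*}
The right sides add up to $\log4=2$. Since $\Phi(x)=\pi_\rho(x)$ and $\Phi(y)=2\kappa_\rho(y)-1$, it follows that
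\[
   2\kappa_{\rho'}(x)-\Phi(x)=1+\pi_{\rho'}(y)-\Phi(y).
\]
By~\eqref{eq:tangent}, this is~\eqref{eq:test} with equality.

\emph{Case 3: $x>\max\{\frac14,x(0)\}$.} Take $\rho'=\gamma(x)<w(0)$. Both $\pi_{\rho'}-\pi_{w(0)}$ and $\pi_{w(0)}-\Phi$ are maximal at $0$, by Lemma~\ref{lem:overlap}(c) and~\eqref{eq:tangent}. So the maximum in~\eqref{eq:test} equals $h(\rho')-2h(\rho)+1$. By~\eqref{eq:edge} and Lemma~\ref{lem:overlap}(d),
\[
   2\kappa_{\rho'}(x)-\Phi(x)=2+h(\rho')-h(x)-\pi_\rho(x)\ge2+h(\rho')-2h(\rho),
\]
which is~\eqref{eq:test}.

Lemma~\ref{lem:reference} now gives the theorem.
\end{proof}

\section{qLDPC codes at the hashing bound}\label{sec:ldpc}

\begin{theorem}[qLDPC codes with short lists]\label{thm:ldpc}
Let $0<\rho<3/4$ and $0<\eps<1-h(\rho)$. Put $t=\lceil8/\rho^2\rceil$ and $L=\lceil3\cdot4^t/\eps\rceil$. There is an infinite qLDPC family of stabilizer codes on qubits, of rate at least $1-h(\rho)-\eps$, that are $(\rho,L)$-QLD.
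\end{theorem}

The hypothesis forces $\rho<0.19$. We use two published ingredients.
\begin{enumerate}[leftmargin=2em]
\item \textbf{Outer codes}~\cite{PK22}. There are $\delta_{\rm out}>0$ and an infinite qLDPC family of qubit codes with rate at least $1-\eps/2$ and relative distance at least $\delta_{\rm out}$. We write $\nu$ for the block length of an outer code.
\item \textbf{Expanders}~\cite{MSS18}. For every $d\ge3$ and every $\nu$, there is a $d$-regular bipartite multigraph with $\nu$ vertices on each side whose normalized second singular value is at most $2/\sqrt d$.
\end{enumerate}
Fix the constants
\[
   \eta=\frac1{24L},\qquad b=\frac{5L^2}\eta,\qquad
   d>\frac{16L^22^{L^2}}{\eta^2\min\{\eta,\delta_{\rm out}\}},\qquad m=bd,
\]
with $d$ an integer. Choose $\tau\in[h(\rho)+\eps/4,\,h(\rho)+\eps/2]$ so that $\tau m$ is an integer. This is possible because $m\ge4/\eps$.

\subsection{The inner code}

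Let $B$ be a binary vector space of dimension at most $L$. It has at most $2^{L^2}$ subspaces. A \emph{profile} on $B$ is a finite sequence $\cZ=(Z_i)$ of subspaces of $B$. A linear map from $B$ to a direct sum \emph{obeys} $\cZ$ if its $i$th component vanishes on $Z_i$ for every $i$. The \emph{potential} of a subspace $U\le B$ is
\[
   f_\cZ(U)\defeq2\,\mathbb E_i\bigl[\dim U-\dim(U\cap Z_i)\bigr]-\tau\dim U,
\]
where $i$ is a uniformly random index.

\begin{lemma}[Random symplectic maps]\label{lem:orbit}
Let $Y,Y':B\to\cE_m$ be linear, with $\rank Y=a$. If $g$ is a uniformly random symplectic automorphism of $\cE_m$, then $\Pr[gY=Y']\le2^{-2ma+a^2}$. The probability is zero unless $\ker Y=\ker Y'$.
\end{lemma}

\begin{proof}
By Witt's theorem, $g$ sends a basis of $Y(B)$ to a uniformly random independent $a$-tuple with the same pairwise symplectic products. After $i<a$ vectors of such a tuple have been chosen, there are at least $2^{2m-i}-2^i\ge2^{2m-i-1}$ choices for the next. So there are at least $2^{2ma-a^2}$ such tuples.
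\end{proof}

\begin{lemma}[Inner code]\label{lem:inner}
There is an isotropic subspace $S_{\rm in}\le\cE_m=(\cE_b)^d$ of dimension $\tau m$ with the following property. For every $B$ of dimension at most $L$, every profile $\cZ$ of length $d$ on $B$, and every $U_0\le B$, the number of linear maps $B\to S_{\rm in}^\perp$ that obey $\cZ$ and have kernel $U_0$ is at most
\[
   2^{m(f_\cZ(B)-f_\cZ(U_0)+\eta)} .
\]
\end{lemma}

\begin{proof}
Let $S_{\rm in}$ be the image of a fixed isotropic subspace under a random symplectic automorphism. Put $a=\dim B-\dim U_0$. The number of maps $B\to\cE_m$ that obey $\cZ$ and vanish on $U_0$ is
\[
   2^{2b\sum_i(\dim B-\dim(U_0+Z_i))}=2^{m(f_\cZ(B)-f_\cZ(U_0)+\tau a)} .
\]
A fixed normalizer has $2^{(2-\tau)m}$ elements. By Lemma~\ref{lem:orbit}, a map with kernel $U_0$ therefore lands in $S_{\rm in}^\perp$ with probability at most $2^{-\tau ma+L^2}$. By Markov's inequality, the stated bound fails with probability at most $2^{L^2-\eta m}$. There are at most $2^{L^2(d+2)}$ choices of $(\dim B,\cZ,U_0)$. Since $\eta m=5L^2d>L^2(d+3)$, some $S_{\rm in}$ works for all of them.
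\end{proof}

\subsection{The construction}

\begin{construction}[AEL code with random right blocks]\label{con:code}
Place $b$ qubits on each edge of the expander, so that there are $n=\nu m$ qubits in all. The $m$ qubits at a vertex form its \emph{block}.

Put the inner code on every left block. It has $(1-\tau)m$ logical qubits. For each index $a\le(1-\tau)m$, put a copy of the outer code on the $a$th logical qubits of the $\nu$ left blocks. Let $S_0$ be the resulting stabilizer space, and let $N_0=S_0^\perp$.

Let $g$ act on the right blocks by independent, uniformly random symplectic automorphisms. The final code has stabilizer space $gS_0$ and normalizer $gN_0$.
\end{construction}

The rate is at least $(1-\tau)(1-\eps/2)\ge1-h(\rho)-\eps$. Each generator of $S_0$ meets a bounded number of left blocks, each left block meets a bounded number of generators, and each block meets at most $d$ blocks on the other side. So the final code is qLDPC for every $g$. An element of $N_0\setminus S_0$ induces a nontrivial logical operator of some copy of the outer code. Hence it is nonzero on at least $\delta_{\rm out}\nu$ left blocks.

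\subsection{Tuples in the normalizer}

From now on $B=\F_2^L$, and profiles are indexed by the right vertices. For each profile $\cZ$, fix a subspace $U_\cZ\le B$ that minimizes $f_\cZ(U)+4\eta\dim U$ and has the least dimension among the minimizers. Writing $f=f_\cZ$ and $U=U_\cZ$, we have
\begin{equation}\label{eq:canonical}
   f(U)-f(U_0)<-4\eta\quad\text{for }U_0\subsetneq U,
   \qquad
   f(U_0)\ge f(U)-4\eta L\quad\text{for all }U_0\le B .
\end{equation}
The subspace $U_\cZ$ collects the combinations that the profile forces to be stabilizers.

\begin{lemma}[Counting in the AEL code]\label{lem:ael}
Let $\cM$ be the set of linear maps $Y:B\to N_0$ that obey $\cZ$. Then $Y(U)\subseteq S_0$ for every $Y\in\cM$, and
\[
   |\cM|\le2^{n(f(B)-f(U)+10\eta L)} .
\]
\end{lemma}

\begin{proof}
For a left vertex $j$, let $\cZ^j$ be the length-$d$ profile read from its neighbors, and let $f_j$ be its potential. The component $Y^j$ of $Y$ on the left block $j$ maps $B$ into $S_{\rm in}^\perp$ and obeys $\cZ^j$.

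For a fixed $U_0$, the value $f_j(U_0)+\tau\dim U_0$ is the average, over the neighbors of $j$, of a function with values in $[0,2L]$. The singular value bound gives $\mathbb E_j(f_j(U_0)-f(U_0))^2\le16L^2/d$. Call $j$ \emph{good} if $|f_j(U_0)-f(U_0)|\le\eta$ for all $U_0\le B$. By Chebyshev's inequality and the choice of $d$, the fraction of vertices that are not good is less than $\min\{\eta,\delta_{\rm out}\}$.

Let $j$ be good. Apply Lemma~\ref{lem:inner} to the coefficient space $U$ and the profile obtained by intersecting $\cZ^j$ with $U$. For $U_0\subsetneq U$, \eqref{eq:canonical} shows that the number of maps with kernel $U_0$ is less than $2^{-\eta m}<1$. Hence $Y^j$ vanishes on $U$. Every element of $Y(U)$ is therefore supported on fewer than $\delta_{\rm out}\nu$ left blocks, and so lies in $S_0$.

Now apply Lemma~\ref{lem:inner} to $B$ and sum over the kernels. By~\eqref{eq:canonical}, at a good vertex the number of choices for $Y^j$ is at most
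\[
   2^{L^2}\,2^{m(f(B)-f(U)+4\eta L+3\eta)},
\]
and this bound is at least $1$. At any other vertex there are at most $2^{2mL}$ choices. Multiplying over $j$ and using $L^2\le\eta m$ gives the bound on $|\cM|$.
\end{proof}

Say that $X:B\to\cE_n$ \emph{has profile} $\cZ$ if its component $X_i$ on the $i$th right block has kernel exactly $Z_i$, for every $i$. The next proposition says that, modulo $U_\cZ$, the final normalizer behaves like a random subspace of codimension $\tau n$.

\begin{proposition}[Random behavior modulo stabilizers]\label{prop:tuples}
Let $U=U_\cZ$ and $\ell=L-\dim U$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $X$ has profile $\cZ$ and $X(B)\subseteq gN_0$, then $X(U)\subseteq gS_0$.
\item Let $\cX$ be a fixed set of maps with profile $\cZ$, at most $M$ of which have any given restriction to $U$. Then
\[
   \Pr_g\bigl[X(B)\subseteq gN_0\text{ for some }X\in\cX\bigr]\le M\,2^{-n(\tau\ell-11\eta L)} .
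\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $X$ has profile $\cZ$ and $X(B)\subseteq gN_0$, then $g^{-1}X\in\cM$. So (a) follows from Lemma~\ref{lem:ael}.

We have $2m\sum_i\rank X_i=n(f(B)+\tau L)$. By Lemma~\ref{lem:orbit} and independence across the right blocks, a fixed $X\in\cX$ satisfies
\[
   \Pr[X(B)\subseteq gN_0]\le|\cM|\,2^{-n(f(B)+\tau L)+L^2\nu}\le2^{-n(f(U)+\tau L-11\eta L)} .
\]
The number of possible restrictions to $U$ is at most $2^{n(f(U)+\tau\dim U)}$. So $|\cX|$ is at most $M$ times this number, and a union bound gives (b).
\end{proof}

\subsection{The list size}

The next lemma is the argument of~\cite{GHK11}, adapted to Pauli weight and to arbitrary shifts. A random label is \emph{$\rho$-depolarizing} if its coordinates are independent and each nonzero value has probability $\rho/3$.

\begin{lemma}[Many combinations are rarely all light]\label{lem:chain}
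Let $\Sigma\subseteq\F_2^k$ satisfy $|\Sigma|>4^{t-1}(k+1)$, and fix $T_c\in\cE_n$ for each $c\in\Sigma$. If $F_1,\ldots,F_k$ are independent $\rho$-depolarizing labels, then
\[
   \Pr\Bigl[\wt\Bigl(T_c+\sum_ic_iF_i\Bigr)\le\rho n\text{ for all }c\in\Sigma\Bigr]\le2^{-2n}.
\]
\end{lemma}

\begin{proof}
We first find $v\in\F_2^k$ and $c^1,\ldots,c^t\in\Sigma$ such that each $c^j+v$ has two nonzero coordinates outside the supports of its predecessors. We use induction on $t$. Since $|\Sigma|>k+1$, the Sauer--Shelah lemma gives two coordinates on which $\Sigma$ takes all four patterns. Set $v$ equal to the most frequent pattern on these coordinates, and let $c^t$ have the complementary pattern. If $t>1$, apply the induction hypothesis to the elements with the most frequent pattern, on the remaining $k-2$ coordinates.

Next, let $F,F'$ be independent $\rho$-depolarizing labels and let $T$ be fixed. Each coordinate of $F+F'+T$ is nonzero with probability at least $2\rho-\frac43\rho^2\ge\frac32\rho$. By Hoeffding's inequality, $\Pr[\wt(F+F'+T)\le\rho n]\le2^{-\rho^2n/2}$.

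Finally, fix $T'\in\cE_n$ and consider the $t$ events
\[
   \wt\Bigl(T_{c^j}+T'+\sum_i(c^j+v)_iF_i\Bigr)\le\rho n\qquad(1\le j\le t).
\]
Each involves two labels that do not occur in the earlier ones. So all of them hold with probability at most $2^{-t\rho^2n/2}\le2^{-4n}$. The event in the statement implies that they all hold for $T'=\sum_iv_iF_i$. A union bound over the $4^n$ values of $T'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldpc}]
Write $h=h(\rho)$. Let $e_1,\ldots,e_L$ be the standard basis of $B$, and put $e_0=0$. Suppose that the code of Construction~\ref{con:code} is not $(\rho,L)$-QLD. Then there are stabilizer-distinct errors $E_0,\ldots,E_L$ of weight at most $\rho n$ with a common syndrome. The linear map defined by $X(e_j)=E_j+E_0$ sends $B$ into $gN_0$. Let $\cZ$ be its profile. By Proposition~\ref{prop:tuples}(a), the vectors $e_0,\ldots,e_L$ are distinct modulo $U=U_\cZ$.

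Fix a profile $\cZ$ with this property, and put $\ell=L-\dim U$. Let $\cX$ be the set of maps $X$ with profile $\cZ$ for which there is a label $E_0$ such that $E_j\defeq E_0+X(e_j)$ has weight at most $\rho n$ for all $0\le j\le L$. We bound the number $M$ in Proposition~\ref{prop:tuples}(b).

Fix the restriction of $X$ to $U$. Choose $J\subseteq\{1,\ldots,L\}$ such that $(e_j)_{j\in J}$ is a basis of $B/U$. Then $X$ is determined by the $\ell+1$ labels $E_i$ with $i\in J\cup\{0\}$. Each label of weight at most $\rho n$ has probability at least $2^{-hn}$ under the $\rho$-depolarizing distribution. Hence $M\le2^{(\ell+1)hn}$. If $\ell\ge8/\eps$, this gives
\[
   M\,2^{-\tau\ell n}\le2^{(h-\ell\eps/4)n}\le2^{-n}.
\]

Suppose instead that $\ell<8/\eps$. Each of $E_0,\ldots,E_L$ equals a fixed shift from $X(U)$ plus a linear combination of the $\ell+1$ chosen labels. The $L+1$ coefficient vectors are distinct, because the $e_j$ are distinct modulo $U$. Since $L+1>4^{t-1}(\ell+2)$, Lemma~\ref{lem:chain} applies with $k=\ell+1$. It gives $M\le2^{((\ell+1)h-2)n}$, and again $M\,2^{-\tau\ell n}\le2^{-n}$.

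There are at most $2^{L^2\nu}\le2^{\eta n}$ profiles. By Proposition~\ref{prop:tuples}(b), the code fails to be $(\rho,L)$-QLD with probability at most $2^{-n+12\eta Ln}=2^{-n/2}$.
\end{proof}

\section{Consequences}\label{sec:consequences}

\begin{corollary}[List-decoding capacity]\label{cor:capacity}
We have
\[
   \CLD(\rho)=
   \begin{cases}
      1-H_2(\rho)-\rho\log_23, & 0<\rho\le\rho_0,\\
      0, & \rho\ge\rho_* .
   \end{cases}
\]
In the first range, qLDPC stabilizer codes come within $\eps$ of capacity with list size $O_\rho(1/\eps)$. For $\rho_0<\rho<\rho_*$,
\[
   \max\{0,1-h(\rho)\}\le\CLD(\rho)\le1-h(\rho_0)<0.0203 .
\]
\end{corollary}

\begin{proof}
The lower bounds follow from Theorem~\ref{thm:ldpc} and Lemma~\ref{lem:stab}. The upper bounds follow from Theorems~\ref{thm:capacity} and~\ref{thm:threshold}, since $\CLD$ is nonincreasing.
\end{proof}

Let $Q(\rho)$ be the quantum capacity of the depolarizing channel that applies each of the three nontrivial Pauli operators with probability $\rho/3$.

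\begin{corollary}[Separation from stochastic noise]\label{cor:sep}
For $\rho_*\le\rho\le0.194868$ we have $\CLD(\rho)=0<Q(\rho)$.
\end{corollary}

\begin{proof}
Building on~\cite{AKL+26}, Krohn-Grimberghe~\cite{KG26} certified in exact arithmetic that a $45$-qubit input state has positive coherent information at $\rho=0.194868$. Coherent information is an achievable rate~\cite{Dev05}, and $Q$ is nonincreasing on $[0,3/4]$. So $Q(\rho)>0$ throughout the interval. Theorem~\ref{thm:threshold} gives $\CLD(\rho)=0$.
\end{proof}

Ahmed et al.~\cite{ABL+26} report positive capacity up to about $0.2029$, which would widen the interval accordingly. Leung and Smith~\cite{LS08} asked whether adversarial noise can be corrected at the depolarizing capacity with a negligible secret key. Corollary~\ref{cor:sep} shows that their method, which starts from a list-decodable code, cannot achieve this at all radii.

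\begin{remark}[The remaining interval]
For $\rho_0<\rho<\rho_*$ we have $w(0)<\rho$ in~\eqref{eq:matching}, so the slope comparison behind Theorem~\ref{thm:capacity} already fails at weight zero. We do not know whether $\CLD(\rho)=\max\{0,1-h(\rho)\}$ on this interval. Our bounds place the largest radius of positive capacity between $0.1892$ and $0.1920$.
\end{remark}

\end{document}
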